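\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\dimN}{\dim_{\rm Nag}}
\newcommand{\Con}{\operatorname{Con}}
\newcommand{\Dd}{\Delta\mathrm d\,}

\begin{document}

\title[CAT($-1$) uniformization in the optimal dimension]{CAT($-1$) uniformization of Gromov hyperbolic spaces in the optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every geodesic Gromov hyperbolic space of asymptotic dimension $N$ is, after rescaling, roughly isometric to an $N$-dimensional $\CAT(-1)$ simplicial complex with finitely many shapes. The complex lies over the Poincar\'e half-space $\HH^N$, and its height is prescribed by a Busemann function. The dimension cannot be lowered, and every scaling factor below the Bonk--Foertsch threshold is allowed. Neither properness nor rough starlikeness is assumed. In particular, every hyperbolic group $G$ is roughly similar to a $\CAT(-1)$ complex of bounded valence and dimension $\dim\partial_\infty G+1$.
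\end{abstract}

\maketitle

\section{Introduction and main results}

In the Poincar\'e half-space model of $\HH^N$, the height of a point is $e^{-b}$, where $b$ is a Busemann function. Bonk, Heinonen and Koskela \cite{BHK} found an analogue of the ball model for proper geodesic Gromov hyperbolic spaces. Butler \cite{Bu} and Zhou, Ponnusamy and Rasila \cite{ZPR} used the densities $e^{-\kappa b}$ to obtain an analogue of the half-space model. These models are conformal deformations of the given space, so they retain its local structure, which may be arbitrary.

The classical uniformization theorem does more: it produces a space of the same dimension with a true curvature bound. Whether coarse negative curvature can be replaced by true negative curvature is a question going back to Gromov \cite{Gr}. The basic positive result is the following.

\begin{thm}[Bonk and Schramm \cite{BS}]\label{t-BS}
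Every geodesic Gromov hyperbolic space of bounded growth is roughly similar to a convex subset of $\HH^m$ for some $m$.
\end{thm}

Here $m$ is not controlled by the dimension of the given space. Indeed, $m-1$ is at least the conformal dimension of the boundary, and this can be arbitrarily large for groups with one-dimensional boundary \cite{Bou}. The growth assumption also excludes important examples, such as curve graphs.

Our main result gives a $\CAT(-1)$ model whose dimension is the asymptotic dimension of the given space. We replace $\HH^m$ by a many-sheeted space over $\HH^N$. Write $\kappa_0(X)=\sqrt{-K_u(X)}\in(0,\infty]$, where $K_u(X)$ is the asymptotic upper curvature of Bonk and Foertsch \cite{BF}; see Subsection \ref{s-Bus}. By a \emph{hyperbolic complex} we mean a connected simplicial complex built from simplices of constant curvature $-1$ of finitely many isometry types, with its intrinsic metric.

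\begin{thm}\label{t-main}
For each $N\geq1$ there is a geodesic triangulation $\T$ of the half-space $\HH^N$, invariant under a cocompact lattice, with the following property. Let $(X,d)$ be a geodesic Gromov hyperbolic space with $\asdim X\leq N$, let $0<\kappa<\kappa_0(X)$, and let $b$ be a Busemann function on $X$ or the distance from a point. Then there exist
\begin{enumerate}
\item a $\CAT(-1)$ hyperbolic complex $W$ of dimension at most $N$,
\item a simplicial map $\Pi:W\to\T$ which is isometric on each simplex, and
\item a rough isometry $\varphi:(X,\kappa d)\to W$,
\end{enumerate}
such that the height of $\Pi(\varphi(x))$ is comparable to $e^{-\kappa b(x)}$. If $X$ has bounded growth, then $W$ can be chosen to have bounded valence.
\end{thm}

\begin{rem}
For $\kappa>\kappa_0(X)$, the space $(X,\kappa d)$ is not roughly isometric to any $\CAT(-1)$ space \cite{BF}. Thus the range of $\kappa$ is optimal, apart from the endpoint, which we do not treat. Some hypothesis is needed for this range: Foertsch and Schroeder \cite[Theorem 1.5]{FS} constructed a hyperbolic space for which $\kappa\leq\kappa_0(X)/2$ is necessary.
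\end{rem}

Several related results are known in nonpositive curvature. Buyalo, Dranishnikov and Schroeder \cite{BDS} embedded each hyperbolic group $G$ quasi-isometrically in a product of $\dim\partial_\infty G+1$ trees. Haglund and Wise \cite{HW} showed that $G$ is quasi-isometric to a $\CAT(0)$ cube complex. Petyt \cite{Pe} proved that a hyperbolic space is quasi-isometric to a finite-dimensional $\CAT(0)$ cube complex exactly when its asymptotic dimension is finite. In negative curvature, Theorem \ref{t-main} leads to a characterization in each dimension.

\begin{thm}\label{t-char}
Let $X$ be a geodesic metric space and $N\geq1$. The following are equivalent.
\begin{enumerate}
\item $X$ is Gromov hyperbolic and $\asdim X\leq N$.
\item $X$ is roughly similar to a $\CAT(-1)$ hyperbolic complex of dimension at most $N$.
\item $X$ is quasi-isometric to such a complex.
\end{enumerate}
\end{thm}

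Thus curve graphs have $\CAT(-1)$ models whose dimension is at most linear in the complexity of the surface, by \cite{BB}. For groups we obtain the following.

\begin{cor}\label{c-group}
Let $G$ be an infinite hyperbolic group and $N=\dim\partial_\infty G+1$. The Cayley graph of $G$ for any finite generating set is roughly similar to an $N$-dimensional $\CAT(-1)$ hyperbolic complex of bounded valence. No proper $\CAT(0)$ space of covering dimension less than $N$ is quasi-isometric to $G$.
\end{cor}

If $G$ is torsion-free, then $N$ is its cohomological dimension \cite{BM}. The model cannot be made equivariant in general. Brady and Crisp \cite{BC} found a two-dimensional hyperbolic group with no geometric action on a two-dimensional $\CAT(-1)$ space, and a hyperbolic group with no geometric $\CAT(0)$ action is announced in \cite{OA}. Corollary \ref{c-group} shows that these obstructions disappear when the action is forgotten.

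The construction also gives a universal space which, unlike a product of trees, is itself hyperbolic.

\begin{cor}\label{c-univ}
For each $N\geq 1$ there is an $N$-dimensional $\CAT(-1)$ hyperbolic complex $\mathbb U^N$ such that a separable geodesic Gromov hyperbolic space has asymptotic dimension at most $N$ if and only if it is roughly similar to a convex subcomplex of $\mathbb U^N$.
\end{cor}

Let us describe the method. We place $X$ in a half-space over a metric space $Z$ of Nagata dimension at most $N-1$. A theorem of David \cite{Da} folds $Z$ into $\R^{N-1}$. We separate the folds by doubling $\HH^N$ over many regions. This step is modeled on Laakso's spaces \cite{La}, Bourdon's buildings \cite{Bou}, and the inverse limits which Cheeger and Kleiner \cite{CK} associate to Lipschitz light maps.

There are two difficulties. Doubling over overlapping regions usually creates positive curvature. Also, in a $\CAT(-1)$ space the convex hull of a quasiconvex set need not stay near the set \cite{An}. Both are resolved by Lemma \ref{l-cap}, which gives a large family of convex sets such that the nearest point projection onto any one of them preserves all the others.

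Section \ref{sec-2} collects definitions and quoted results. In Section \ref{sec-3} we construct $Z$ and estimate its dimension. Many-sheeted half-spaces are studied in Section \ref{sec-4}, and the results stated above are proved in Section \ref{sec-5}.

\section{Preliminaries}\label{sec-2}

\subsection{Notation}
We write $s\vee t=\max\{s,t\}$ and $s\wedge t=\min\{s,t\}$. The relations $s\doteq t$, $s\lesssim t$ and $s\asymp t$ mean $|s-t|\leq C$, $s\leq Ct$ and $t/C\leq s\leq Ct$, respectively. The constant $C$ may depend on the fixed data, but not on the points or chains under consideration.

\subsection{Metric geometry}
A map $f$ is a \emph{rough isometric embedding} if $d(f(x),f(y))\doteq d(x,y)$. It is a \emph{rough isometry} if, in addition, every point of the target is within a fixed distance of the image. A \emph{rough similarity} is a rough isometry after rescaling the metric of the source. A space has \emph{bounded growth} if there is $r>0$ such that, for every $R$, each ball of radius $R$ is covered by at most $M(R)<\infty$ balls of radius $r$.

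We use the following facts from \cite{BH}. A hyperbolic complex is a complete geodesic space, and its geodesic segments are finite concatenations of segments in simplices \cite[Chapter I.7]{BH}. In a complete $\CAT(-1)$ space, the nearest point projection onto a nonempty closed convex set is $1$-Lipschitz. Conversely, the image of a $1$-Lipschitz retraction is closed and convex, by uniqueness of geodesics. Finally, Reshetnyak's theorem \cite[II.11.3]{BH} says that any family of copies of a complete $\CAT(-1)$ space, glued along a nonempty closed convex subset, is $\CAT(-1)$.

For a metric space $(Z,\sigma)$, let $\Con(Z)=Z\times(0,\infty)$ with the metric
$$
d_C\big((x,t),(x',t')\big)=2\log\frac{\sigma(x,x')+t\vee t'}{\sqrt{tt'}},
$$
as in \cite[Section 7]{BS}. We put $n=N-1$ and $\HH=\HH^N=\R^n\times(0,\infty)$, where $\R^0$ is a point. Up to an absolute additive constant, the hyperbolic metric is given by the same formula:
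\begin{equation}\label{e-H}
d_\HH\big((u,t),(u',t')\big)\doteq2\log\frac{|u-u'|+t\vee t'}{\sqrt{tt'}}.
\end{equation}

\subsection{Dimensions}
A metric space has \emph{asymptotic dimension} at most $m$ if for each $\lambda>0$ it has a cover by sets of diameter at most $D(\lambda)<\infty$ such that each set of diameter at most $\lambda$ meets at most $m+1$ members. For a family of spaces, the bound holds \emph{uniformly} if one function $D$ works for all of them. If $D$ can be taken linear, then the \emph{Nagata dimension} $\dimN$ is at most $m$.

\begin{thm}[Bell and Dranishnikov \cite{BD1,BD2}]\label{t-BD}
\mbox{}
\begin{enumerate}
\item Let $X=\bigcup_\alpha X_\alpha$, where $\asdim X_\alpha\leq m$ uniformly. Suppose that for each $r$ there is $X^r\subset X$ with $\asdim X^r\leq m$ such that the sets $X_\alpha\setminus X^r$ are at mutual distances at least $r$. Then $\asdim X\leq m$.
\item Let $X$ be geodesic and $h:X\to\R$ Lipschitz. If, for each $R$, the sets $h^{-1}([r,r+R])$, $r\in\R$, have asymptotic dimension at most $m$ uniformly, then $\asdim X\leq m+1$.
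\end{enumerate}
\end{thm}

An \emph{$r$-component} of a set is an equivalence class for the relation of being joined within the set by a finite chain with steps at most $r$. A Lipschitz map $f:Z\to\R^n$ is \emph{Lipschitz light} if there is $M\geq1$ such that, for all $r>0$ and all $V\subset\R^n$ of diameter at most $r$, the $r$-components of $f^{-1}(V)$ have diameter at most $Mr$.

\begin{thm}[David \cite{Da}]\label{t-David}
If $\dimN(Z,\sigma)\leq n$ and $0<\alpha<1$, then $(Z,\sigma^\alpha)$ admits a Lipschitz light map to $\R^n$.
\end{thm}

A cover of a metric space $U$ is \emph{uniform} if every ball of some fixed positive radius lies in a member. We write $\Dd U\leq m$ if each uniform cover has a uniform refinement of multiplicity at most $m+1$. The \emph{Samuel compactification} $sU$ is the spectrum of the algebra of bounded uniformly continuous functions on $U$. Let $\dim$ denote covering dimension.

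\begin{thm}\label{t-top}
\mbox{}
\begin{enumerate}
\item {\rm(Isbell \cite[Chapter V]{Is})} If $\Dd U<\infty$, then $\Dd U=\dim sU$.
\item {\rm(Morita \cite{Mo})} If $K$ is a nonempty compact Hausdorff space, then $\dim(K\times[0,1])=\dim K+1$.
\end{enumerate}
\end{thm}

\section{Gromov hyperbolic spaces}\label{sec-3}

Throughout this section, $X$, $N$, $\kappa$ and $b$ are as in Theorem \ref{t-main}.

\subsection{Gromov products and Busemann functions}\label{s-Bus}
Put $(x|y)_o=\frac12(d(x,o)+d(y,o)-d(x,y))$. The space $X$ is \emph{$\delta$-hyperbolic} if $(x|y)_o\geq(x|z)_o\wedge(z|y)_o-\delta$ for all points. With a larger constant, this extends to points of the Gromov boundary $\partial_\infty X$.

Following \cite{BF}, let $\kappa_0(X)$ be the supremum of all $a>0$ for which there are $o\in X$ and $c\geq0$ such that
\begin{equation}\label{e-AC}
(x_0|x_m)_o\geq\min_{1\leq i\leq m}(x_{i-1}|x_i)_o-\frac1a\log m-c
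\end{equation}
for all chains $x_0,\dots,x_m$ in $X$. The choice of $o$ affects only $c$. Iterating the $\delta$-inequality shows that $\kappa_0(X)>0$.

The \emph{Busemann function} based at $\xi\in\partial_\infty X$ is $b(x)=(\xi|o)_x-(\xi|x)_o$. For this function, and for $b=d(o,\cdot)$, put
$$
(x|y)_b=\tfrac12\big(b(x)+b(y)-d(x,y)\big).
$$
In both cases $|b(x)-b(y)|\leq d(x,y)+C$. For a Busemann function we also have \cite[Chapter 3]{BuSc}
\begin{equation}\label{e-Bus}
\begin{split}
(x|y)_b&\doteq(x|y)_o-(x|\xi)_o-(y|\xi)_o,\\
b(y)-b(x)&\doteq d(x,y)-2(y|\xi)_x.
\end{split}
\end{equation}
Define
$$
\rho(x,y)=e^{-\kappa(x|y)_b},\qquad\rho(x)=\rho(x,x)=e^{-\kappa b(x)}.
$$
Then
\begin{equation}\label{e-rho}
\rho(x)\vee\rho(y)\lesssim\rho(x,y),\qquad \kappa d(x,y)=2\log\frac{\rho(x,y)}{\sqrt{\rho(x)\rho(y)}}.
\end{equation}
The next lemma adapts the construction of visual metrics in \cite{BF}.

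\begin{lem}\label{l-chain}
There is $A\geq1$ such that $\rho(x_0,x_m)\leq A\sum_{i=1}^m\rho(x_{i-1},x_i)$ for all chains in $X$.
\end{lem}

\begin{proof}
First let $b=d(o,\cdot)$. By \eqref{e-AC}, there are $C$ and $\theta<1$ such that
$$
\rho(x_0,x_m)\leq Cm^\theta\max_i\rho(x_{i-1},x_i).
$$
Choose an integer $A\geq1$ with $C(2A)^\theta\leq A$, and argue by induction on $m$. The case $m=1$ is clear. Let $S_i$ be the sum over the first $i$ links and $S=S_m$. Mark the $i$th link if $(S_{i-1},S_i]$ contains a multiple of $S/A$. At most $A$ links are marked, and the last link is one of them. Each maximal run of unmarked links has sum less than $S/A$, so by induction the value of $\rho$ at its endpoints is at most $S$. Replacing each run by one link gives $\rho(x_0,x_m)\leq C(2A)^\theta S\leq AS$.

Now let $b$ be a Busemann function. Put $\rho_o(x,y)=e^{-\kappa(x|y)_o}$ and $w(x)=e^{-\kappa(x|\xi)_o}$. By \eqref{e-Bus}, $\rho(x,y)\asymp\rho_o(x,y)/(w(x)w(y))$. Hyperbolicity gives $C\geq1$ with
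$$
w(y)\leq C\big(w(x)\vee\rho_o(x,y)\big),\qquad\rho_o(x,y)\leq C\big(w(x)\vee w(y)\big).
$$
We may assume that $w(x_0)\leq w(x_m)$. Let $i$ be the first index with $w(x_i)>Cw(x_0)$, or $i=m$ if there is none. For $1\leq l\leq i$ we have $w(x_{l-1})w(x_l)\leq C^2w(x_0)w(x_i)$. The first case therefore gives
$$
\sum_{l=1}^i\rho(x_{l-1},x_l)\gtrsim\frac{\rho_o(x_0,x_i)}{w(x_0)w(x_i)}\asymp\rho(x_0,x_i).
$$
If $i=m$, we are done. Otherwise $w(x_i)\leq C\rho_o(x_0,x_i)$, and so $\rho(x_0,x_i)\gtrsim1/w(x_0)\gtrsim\rho(x_0,x_m)$.
\end{proof}

\subsection{A half-space containing $X$}
Let $Z$ be a maximal $r_0$-separated subset of $X$, where $r_0\geq1$. If $X$ has bounded growth, we take $r_0$ so large that the number of points of $Z$ in a ball is bounded in terms of the radius. For distinct $x,y\in Z$, let $\sigma(x,y)$ be the infimum of the sums in Lemma \ref{l-chain} over chains from $x$ to $y$, and put $\sigma(x,x)=0$. Then $\sigma$ is a metric, and $\sigma\asymp\rho$ off the diagonal. From now on $Z$ carries this metric. Set
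$$
\iota(x)=(x,\rho(x))\in\Con(Z),\qquad E=\{(x,t)\in\Con(Z):t\geq\rho(x)\}.
$$
By \eqref{e-rho},
\begin{equation}\label{e-iota}
d_C(\iota(x),\iota(y))\doteq\kappa d(x,y)\qquad(x,y\in Z).
\end{equation}
If $b$ is a distance function, then $\sigma\leq\rho\leq1$.

\begin{lem}\label{l-cone}
\mbox{}
\begin{enumerate}
\item Every $(x,t)\in E$ is within a fixed distance $C_1$ of $\iota(Z)$, provided that $t\leq1$ in the case of a distance function.
\item $\asdim\Con(Z)\leq N$.
\item If $X$ has bounded growth, then the cardinality of an $s$-separated subset of $Z$ of diameter at most $Ks$ is bounded in terms of $K$, independently of $s>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $t=\rho(x)e^{\kappa\ell}$ with $\ell\geq0$. We find $x'\in X$ with $d(x,x')=\ell$ and $b(x')\doteq b(x)-\ell$. For a distance function, take $x'$ on a geodesic $[x,o]$. For a Busemann function, take $x'$ on $[x,z_i]$, where $z_i\to\xi$ and $i$ is large. Then $(x'|\xi)_x\doteq\ell$, and \eqref{e-Bus} applies. In both cases $\rho(x')\asymp\rho(x,x')\asymp t$. This remains true when $x'$ is replaced by a point of $Z$ within distance $r_0$, and (1) follows.

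(2) By (1) and \eqref{e-iota}, the set $E$ is within bounded distance of a rough copy of $(X,\kappa d)$, together with a vertical ray in the case of a distance function. Since $N\geq1$, we get $\asdim E\leq N$. The rest of $\Con(Z)$ is the union of the geodesic rays $\{x\}\times(0,\rho(x))$. For $x\neq y$, \eqref{e-rho} gives
$$
d_C\big((x,s),(y,t)\big)\geq\log\frac{\rho(x)}s+\log\frac{\rho(y)}t-C.
$$
Thus the rays are arbitrarily far apart outside a sufficiently large neighborhood of $E$, and Theorem \ref{t-BD}(1) applies.

(3) Let $Z'$ be such a set, with at least two points. Then $\rho(x)\lesssim Ks$ on $Z'$, and $s\leq1$ in the case of a distance function. Fix $\varepsilon\in(0,1)$ with $\log(1/\varepsilon)>C_1$. By \eqref{e-iota}, the points $x\in Z'$ with $\rho(x)\geq\varepsilon s$ form a set whose diameter in $X$ is bounded in terms of $K$. Hence their number is bounded. For the other $x\in Z'$, the points $(x,\varepsilon s)$ lie in $E$. Their mutual distances are greater than $2C_1$ and at most $2\log(1+K/\varepsilon)$. By (1), they give distinct points of $Z$ in a set of bounded diameter in $X$.
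\end{proof}

\subsection{The dimension of the base}
It is essential that $Z$ has dimension one less than $X$. For boundaries of cobounded proper hyperbolic spaces, the corresponding fact is due to Buyalo and Lebedeva \cite{BL}. We have no compactness at our disposal, so we apply the product theorem in a compactification, an idea used by Dranishnikov and Smith \cite{DS}.

\begin{lem}\label{l-drop}
$\dimN Z\leq N-1$.
\end{lem}

\begin{proof}
Let $U$ be the disjoint union of the spaces $(Z,(2^k\sigma)\wedge2)$, $k\in\Z$, with distance $2$ between different copies. By Lemma \ref{l-cone}(2), $\Con(Z)$ has a cover $\mathcal V$ of multiplicity at most $N+1$ by sets of diameter at most some $R$, such that each open unit ball lies in a member. For $T>0$, define maps on the copies of $Z\times[0,1]$ by
$$
\Phi_k(x,s)=\big(x,2^{-k}e^{-T(1+s)}\big)\in\Con(Z).
$$
They satisfy
$$
d_C\big(\Phi_k(x,s),\Phi_k(x',s')\big)=T|s-s'|+2\log\big(1+2^k\sigma(x,x')e^{T(1+s\wedge s')}\big).
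$$
Hence the sets $\Phi_k^{-1}(V)$, with $k\in\Z$ and $V\in\mathcal V$, form a uniform cover of $U\times[0,1]$ of multiplicity at most $N+1$. Two points in one member satisfy $|s-s'|\leq R/T$ and $2^k\sigma(x,x')\leq e^{R/2-T}$. Letting $T\to\infty$, we obtain $\Dd(U\times[0,1])\leq N$. In particular, $\Dd U<\infty$.

Every bounded uniformly continuous function on $U\times[0,1]$ is the uniform limit of its piecewise linear interpolations in the second variable. Consequently $s(U\times[0,1])=sU\times[0,1]$, and Theorem \ref{t-top} gives
$$
\Dd U+1=\dim(sU\times[0,1])=\Dd(U\times[0,1])\leq N.
$$
So $U$ has a cover of multiplicity at most $N$ by sets of diameter at most $1$, such that each closed ball of some radius $\lambda\in(0,1)$ lies in a member. Replace each member $V$ by $\{x:\overline B(x,\lambda)\subset V\}$. On the $k$th copy, this gives a cover of $(Z,\sigma)$ by sets of diameter at most $2^{-k}$, and a set of diameter at most $\lambda2^{-k}$ meets at most $N$ of them. Since $\lambda$ is independent of $k$, the lemma follows.
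\end{proof}

\begin{lem}\label{l-light}
There is a $1$-Lipschitz, Lipschitz light map $f:(Z,\sigma)\to\R^n$.
\end{lem}

\begin{proof}
Choose $\kappa'\in(\kappa,\kappa_0(X))$, and let $\sigma'$ be the metric on $Z$ constructed with $\kappa'$ in place of $\kappa$. Then $\dimN(Z,\sigma')\leq n$ by Lemma \ref{l-drop}, and $\sigma\asymp(\sigma')^{\kappa/\kappa'}$. Apply Theorem \ref{t-David} and multiply the map by a small constant.
\end{proof}

\section{Many-sheeted half-spaces}\label{sec-4}

This section does not involve $X$.

\subsection{A triangulation}
For $a\in\R^n$ and $r>0$, let
$$
D(a,r)=\{(u,t)\in\HH:|u-a|^2+t^2<r^2\}.
$$
This is an open hyperbolic half-space. We use an arithmetic family of hyperplanes, as in \cite{HW}.

\begin{lem}\label{l-tri}
There are a locally finite family $\mathcal H$ of hyperplanes in $\HH$ and a locally finite geodesic triangulation $\T$, both invariant under a cocompact lattice, with the following properties. The simplices have diameter at most $1$, and each closed half-space bounded by a member of $\mathcal H$ is a subcomplex. For all $a\in\R^n$ and $r>0$ there is $D(a',r')$, bounded by a member of $\mathcal H$, with
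\begin{equation}\label{e-dense}
|a-a'|+|r-r'|\leq r/100.
\end{equation}
\end{lem}

\begin{proof}
Use the hyperboloid model of the form $q=x_1^2+\dots+x_N^2-\sqrt2x_0^2$. The sheet-preserving subgroup $\Gamma$ of $O(q,\Z[\sqrt2])$ is a cocompact lattice \cite{Bor}. Let $v\in\Z[\sqrt2]^{N+1}$ with $q(v)>0$. The vectors in $\Gamma v$ whose orthogonal hyperplanes meet a given compact set are bounded. Their Galois conjugates are also bounded, because the conjugate form is positive definite. Thus there are finitely many of them, and the orbit of the hyperplane $v^\perp$ is locally finite.

The directions of such vectors $v$ are dense in $\{q>0\}$. By cocompactness, for each $\varepsilon>0$ there is a union $\mathcal H$ of finitely many orbits whose unit normals are $\varepsilon$-dense in the unit tangent bundle, for a metric invariant under all isometries. If $\varepsilon$ is small, then each geodesic segment of length $1$ is crossed by a member of $\mathcal H$. Moreover, \eqref{e-dense} follows by approximating the vertical unit vector at $(a,r)$. The required $\varepsilon$ does not depend on $(a,r)$, since $(u,t)\mapsto(a+ru,rt)$ is an isometry.

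The family $\mathcal H$ cuts $\HH$ into compact convex polytopes of diameter at most $1$. Let $\T$ be the $\Gamma$-invariant barycentric subdivision of this tessellation.
\end{proof}

Let $\mathcal D$ be the family of the sets $D(a,r)$ bounded by members of $\mathcal H$.

\subsection{Caps}
A \emph{profile} is a bounded $\frac1{10}$-Lipschitz function $g:\R^n\to[0,\infty)$. Its \emph{cap} is
$$
B(g)=\bigcup\{D(a,r)\in\mathcal D:r\leq g(a)\}.
$$
Clearly $g\leq g'$ implies $B(g)\subset B(g')$. The complement $A(g)=\HH\setminus B(g)$ is a nonempty convex subcomplex of $\T$. Let $P_g:\HH\to A(g)$ be the nearest point projection.

\begin{lem}\label{l-cap}
Let $g$ be a profile.
\begin{enumerate}
\item $B(g)=\{(u,t):t<h(u)\}$, where $h$ is $1$-Lipschitz and $\frac9{10}g\leq h\leq\frac{10}9g$.
\item $P_g(A(g'))\subset A(g')$ for every profile $g'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $h(u)$ be the supremum of $\sqrt{r^2-|u-a|^2}$ over all $D(a,r)\in\mathcal D$ with $|u-a|<r\leq g(a)$, and let $h(u)=0$ if there are none. Then $B(g)=\{t<h(u)\}$. Each pair $(a,r)$ in the supremum satisfies
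\begin{equation}\label{e-r}
g(u)\geq g(a)-r/10\geq\tfrac9{10}r,
\end{equation}
so $h\leq\frac{10}9g$. If $g(u)>0$, then \eqref{e-dense} gives $D(a,r)\in\mathcal D$ with $|a-u|+|r-0.95\,g(u)|\leq0.01\,g(u)$. Here $r\leq0.96\,g(u)\leq g(a)$, and hence $h(u)\geq r-|a-u|\geq0.94\,g(u)$.

By these bounds and the local finiteness of $\mathcal H$, the function $h$ is locally a maximum of finitely many of the functions $\sqrt{r^2-|u-a|^2}$ on the open set $\{g>0\}$. If one of them attains the maximum at $u$, then $h(u)\geq0.81\,r$ by \eqref{e-r}. Since $0.81>1/\sqrt2$, its gradient at $u$ has norm $|u-a|/h(u)<1$. Thus $h$ is locally $1$-Lipschitz on $\{g>0\}$. It is continuous on $\R^n$ and vanishes on $\{g=0\}$, so it is $1$-Lipschitz.

(2) Consider the Euclidean cone $\Lambda=\{(v,s)\in\R^n\times\R:|v|\leq s\}$. By (1),
\begin{equation}\label{e-Lambda}
A(g')+\Lambda\subset A(g')
\end{equation}
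for every profile $g'$. It is therefore enough to show that $P_g(p)-p\in\Lambda$ for all $p\in B(g)$.

Let $w$ be the velocity with which the geodesic from $p$ arrives at $P_g(p)$. By \eqref{e-Lambda} for $g$ and the first variation formula, $w$ has nonnegative Euclidean inner product with every vector of $\Lambda$. The cone $\Lambda$ is self-dual, so $w\in\Lambda$. The geodesic lies on a vertical line or on a semicircle orthogonal to $\R^n\times\{0\}$. If the velocity of such a curve lies in $\Lambda$ at some time, then it does so at all earlier times. Integrating the velocity gives $P_g(p)-p\in\Lambda$.
\end{proof}

\subsection{Gluing the sheets}
Let $(g_j)_{j\in J}$ be any family of profiles. For each $j$, let $Q_j$ be a set of \emph{colors} with a distinguished element $*_j$. Write $B_j=B(g_j)$, $A_j=A(g_j)$ and $J(p)=\{j:p\in B_j\}$. Define
$$
Y=\big\{\big(p,(c_j)_{j\in J(p)}\big):p\in\HH,\ c_j\in Q_j,\ c_j=*_j\text{ for all but finitely many }j\big\}.
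$$
For $y\in Y$, denote the first coordinate by $\Pi(y)$ and the colors by $c_j(y)$.

Each $c\in\prod_{j\in J}Q_j$ with $c_j=*_j$ for all but finitely many $j$ defines a section of $\Pi$. Its image is called a \emph{sheet}, and we identify it with $\HH$. The sheets of $c$ and $c'$ meet exactly over
$$
\bigcap\{A_j:c_j\neq c_j'\}.
$$
This is a nonempty convex subcomplex of $\T$, so its intersection with a simplex is a face or is empty. The copies of $\T$ in the sheets therefore make $Y$ a hyperbolic complex of dimension $N$. The map $\Pi$ is simplicial and isometric on each simplex.

A \emph{polygonal path} in $Y$ is a finite concatenation of geodesic segments of sheets. The metric $d_Y$ is the infimum of the lengths of such paths. We will repeatedly use two observations. A map on $Y$ which is $1$-Lipschitz on every sheet is $1$-Lipschitz. The color $c_j$ is constant along every polygonal path which stays over $B_j$.

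Suppose that the sets $Q_j$ are replaced by subsets containing $*_j$. The resulting complex embeds isometrically in $Y$, because sending the other colors to $*_j$ defines a $1$-Lipschitz left inverse of the inclusion.

\begin{lem}\label{l-CAT}
The complex $Y$ is $\CAT(-1)$.
\end{lem}

\begin{proof}
Let $g$ be a profile. By Lemma \ref{l-cap}(2), $P_g$ maps the intersection of any two sheets into itself. Applying $P_g$ in every sheet thus gives a well-defined $1$-Lipschitz retraction
\begin{equation}\label{e-lift}
\widetilde P_g:Y\to\Pi^{-1}(A(g)).
\end{equation}

For a finite set $I\subset J$, let $Y_I\subset Y$ be the complex obtained by replacing $Q_j$ by $\{*_j\}$ for $j\notin I$. We show by induction that $Y_I$ is $\CAT(-1)$. This is clear for $Y_\emptyset=\HH$. Suppose that it holds for $I$, and let $j\notin I$. The retraction \eqref{e-lift} for $Y_I$ shows that the part of $Y_I$ over $A_j$ is closed and convex. The complex $Y_{I\cup\{j\}}$ consists of copies of $Y_I$, indexed by $Q_j$ and glued along this part. It is $\CAT(-1)$ by Reshetnyak's theorem.

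Every finite subset of $Y$ lies in some $Y_I$, and $Y_I$ is isometrically embedded in $Y$. Hence $Y$ is $\CAT(-1)$.
\end{proof}

Next we compute distances. Let $y,y'\in Y$ lie over $p=(u,t)$ and $p'=(u',t')$. Let $J(y,y')$ be the finite set of all $j\in J(p)\cap J(p')$ with $c_j(y)\neq c_j(y')$. With the convention $\max\emptyset=0$, put
$$
L(y,y')=t\vee t'\vee|u-u'|\vee\max_{j\in J(y,y')}g_j(u).
$$

\begin{lem}\label{l-dist}
Up to an absolute additive constant,
$$
d_Y(y,y')\doteq2\log\frac{L(y,y')}{\sqrt{tt'}}.
$$
\end{lem}

\begin{proof}
Write $L=L(y,y')$. There are sheets through $y$ and $y'$ whose colors differ only for $j\in J(y,y')$. By Lemma \ref{l-cap}(1), they meet over $(u,2L)$. Passing through this point gives
$$
d_Y(y,y')\leq\log(2L/t)+1+\log(2L/t').
$$

If $L\leq4(t\vee t'\vee|u-u'|)$, the lower bound follows from \eqref{e-H}, since $\Pi$ is $1$-Lipschitz. Otherwise $L=g_j(u)$ for some $j\in J(y,y')$. Every polygonal path from $y$ to $y'$ then passes over a point $(v,s)\in A_j$. We have $s\geq\frac9{10}g_j(v)\geq\frac9{10}L-|u-v|$ and $|u-u'|<L/4$. Hence both $s+|u-v|$ and $s+|u'-v|$ are at least $L/2$. By \eqref{e-H},
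$$
d_\HH\big(p,(v,s)\big)\geq\log\frac{(s+|u-v|)^2}{st}-C\geq\log\frac L{2t}-C.
$$
The same estimate holds for $p'$ with $t'$ in place of $t$. Adding the two estimates completes the proof.
\end{proof}

Finally, we need enough convex subcomplexes to cut $Y$ down to size. Given a profile $g$, call two points of $\Pi^{-1}(B(g))$ equivalent if they are joined by a polygonal path which stays over $B(g)$. The equivalence classes are the \emph{pockets} of $g$.

\begin{lem}\label{l-pocket}
The complement in $Y$ of any pocket is a convex subcomplex.
\end{lem}

\begin{proof}
Let $O$ be a pocket of $g$. If a closed simplex meets $O$, then its relative interior lies over $B(g)$, because $A(g)$ is a subcomplex. The relative interior is then contained in $O$. Hence $Y\setminus O$ is a subcomplex.

Define a retraction of $Y$ onto $Y\setminus O$ by using $\widetilde P_g$ on $O$ and the identity elsewhere. We check that it is $1$-Lipschitz on each sheet. Only pairs with $p\in O$ and $p'\notin O$ need attention. The segment $[p,p']$ in the sheet contains a point $z\in A(g)$, since otherwise $p'\in O$. Thus
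$$
d_\HH(P_g(p),p')\leq d_\HH(P_g(p),P_g(z))+d_\HH(z,p')\leq d_\HH(p,p').
$$
The retraction is therefore $1$-Lipschitz, and its image is convex.
\end{proof}

\section{Uniformization and asymptotic dimension}\label{sec-5}

\subsection{Auxiliary lemmas}
We return to the setting of Section \ref{sec-3}. Let $f:Z\to\R^n$ be given by Lemma \ref{l-light}, with lightness constant $M$.

For each $k\in\Z$, fix a maximal $2^k$-separated set $\mathcal N_k\subset\R^n$. Let $J$ be the set of pairs $j=(k,a)$ with $a\in\mathcal N_k$. For such a pair, put
$$
r_j=2^k,\qquad g_j(u)=\frac{(2r_j-|u-a|)\vee0}{10},\qquad Z_j=\{x\in Z:|f(x)-a|<3r_j\}.
$$
For given $u$ and $k$, at least one $j$ with $r_j=2^k$ has $g_j(u)\geq r_j/10$, and at most $5^n$ have $g_j(u)>0$. By Lemma \ref{l-cap}(1), if $j\in J((u,t))$, then $g_j(u)>0$ and $r_j>t$.

Let $Q_j$ be the set of $r_j$-components of $Z_j$, or a singleton if $Z_j$ is empty. Each component has diameter at most $6Mr_j$. Fix $x_0\in Z$. Let $*_j$ be the component containing $x_0$ if $x_0\in Z_j$, and any element of $Q_j$ otherwise. Let $Y$ be the complex associated to these data in Section \ref{sec-4}.

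For $(x,t)\in\Con(Z)$, let $F(x,t)$ be the point over $p=(f(x),t)$ whose $j$th color, for $j\in J(p)$, is the component of $Z_j$ containing $x$. This is a point of $Y$. Indeed, $x\in Z_j$ for all $j\in J(p)$. All but finitely many of these $j$ satisfy $r_j\geq\sigma(x,x_0)$, and then $x_0$ lies in $Z_j$ and in the same component as $x$.

\begin{lem}\label{l-embed}
The map $F:\Con(Z)\to Y$ is a rough isometric embedding.
\end{lem}

\begin{proof}
Let $y=F(x,t)$, $y'=F(x',t')$ and $L=L(y,y')$. By Lemma \ref{l-dist}, it suffices to show that $L\asymp t\vee t'\vee\sigma(x,x')$.

If $j\in J(y,y')$, then $x$ and $x'$ lie in different $r_j$-components of $Z_j$, so $g_j\leq r_j<\sigma(x,x')$. Since $f$ is $1$-Lipschitz, we get $L\leq t\vee t'\vee\sigma(x,x')$.

For the reverse inequality we may assume that $x\neq x'$. Choose $j$ with
$$
6Mr_j<\sigma(x,x')\leq12Mr_j,\qquad g_j(f(x))\geq r_j/10.
$$
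Suppose that $L<r_j/20$. Then $g_j(f(x))>2L$ and $g_j(f(x'))>1.9\,L$. By Lemma \ref{l-cap}(1), both $y$ and $y'$ lie over $B_j$. Their $j$th colors differ, since $\sigma(x,x')>6Mr_j$. This gives $L\geq g_j(f(x))>2L$, a contradiction. Hence $L\geq r_j/20\geq\sigma(x,x')/(240M)$.
\end{proof}

Let $W$ be obtained from $Y$ by removing all pockets, of all profiles, which do not meet $F(E)$. By Lemmas \ref{l-CAT} and \ref{l-pocket}, $W$ is a convex subcomplex containing $F(E)$. In particular, it is a $\CAT(-1)$ hyperbolic complex, and its intrinsic metric is the restriction of $d_Y$.

\begin{lem}\label{l-core}
There is an absolute constant $C_2$ with the following property. If $y\in W$ lies over $p=(u,t)$, then there is $x\in Z$ such that
$$
(x,5t)\in E,\qquad d_Y(y,F(x,5t))\leq C_2.
$$
For any given $j\in J(p)$, the point $x$ can be chosen in the component $c_j(y)$.
\end{lem}

\begin{proof}
Consider the profile $g_p(v)=(4t-|v-u|/10)\vee0$. By Lemma \ref{l-cap}(1),
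$$
p\in B(g_p)\subset\{(v,s):|v-u|<40t,\ s<5t\}.
$$
Let $g\leq g_p$ be any profile with $p\in B(g)$. The pocket of $g$ containing $y$ was not removed, so it contains a point $F(x,s)$ with $(x,s)\in E$. Then $|f(x)-u|<40t$ and $s<5t$, so $(x,5t)\in E$. If $g\leq g_i$ for some $i\in J$, then the color $c_i$ is constant on this pocket. Thus
\begin{equation}\label{e-color}
x\in c_i(y)\quad\text{whenever }g\leq g_i.
\end{equation}
If $g_i(u)\geq4t$, then $g_i\geq g_p\geq g$, and \eqref{e-color} shows that $i\notin J(y,F(x,5t))$. Therefore $L(y,F(x,5t))\leq40t$, and Lemma \ref{l-dist} gives the distance bound. Taking $g=g_p$ proves the first assertion.

For the second, take $g=g_p\wedge g_j$. In view of \eqref{e-color}, we only have to check that $p\in B(g)$. If $g_j(u)\geq2t$, this follows from Lemma \ref{l-cap}(1). Otherwise, choose $D(a,r)\in\mathcal D$ containing $p$ with $r\leq g_j(a)$. By \eqref{e-r}, $|u-a|<r<3t$. Hence $g_p(a)>3t>r$, and $D(a,r)\subset B(g)$.
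\end{proof}

\begin{lem}\label{l-valence}
If $X$ has bounded growth, then $W$ has bounded valence.
\end{lem}

\begin{proof}
The triangulation $\T$ has bounded valence. It is therefore enough to bound the cardinality of a set $S\subset W$ of diameter at most $2$ which lies over a single point $p=(u,t)$.

For $y\in S$ and $j\in J(p)$, choose $x_{y,j}\in c_j(y)$ by Lemma \ref{l-core}. The points $F(x_{y,j},5t)$ are at mutual distances at most $2C_2+2$. By Lemma \ref{l-embed}, all the points $x_{y,j}$ lie in a subset of $Z$ of diameter at most $Kt$, where $K$ does not depend on $S$.

If $j\in J(p)$ and $r_j\geq Kt$, it follows that $c_j(y)$ is the same for all $y\in S$. The remaining indices in $J(p)$ satisfy $t<r_j<Kt$, so their number is bounded. For each of them, points in different components are more than $t$ apart. Lemma \ref{l-cone}(3) thus bounds the number of values of $c_j$ on $S$. A point over $p$ is determined by its colors, and the lemma follows.
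\end{proof}

\subsection{Proof of Theorem \ref{t-main}}
For $x\in X$, choose $x'\in Z$ with $d(x,x')\leq r_0$, and put $\varphi(x)=F(\iota(x'))\in W$. By \eqref{e-iota} and Lemma \ref{l-embed}, $\varphi$ is a rough isometric embedding of $(X,\kappa d)$. The height of $\Pi(\varphi(x))$ is $\rho(x')\asymp e^{-\kappa b(x)}$. The assertion on valence is Lemma \ref{l-valence}.

If $b$ is a Busemann function, then Lemmas \ref{l-core}, \ref{l-cone}(1) and \ref{l-embed} show that every point of $W$ is within bounded distance of $\varphi(X)$. This proves the theorem in that case.

If $b$ is a distance function, we must also remove the top of $W$. In this case $Z$ has diameter at most $1$. Hence $Q_j$ is a singleton unless $r_j<1$ and $Z_j\neq\emptyset$. The caps $B_j$ with more than one color, together with $\Pi(\varphi(X))$, therefore lie in a Euclidean bounded set. By \eqref{e-dense}, they lie in some $D\in\mathcal D$. All sheets coincide over $\HH\setminus D$. So the nearest point projection onto $\overline D$, applied in every sheet, is a well-defined $1$-Lipschitz retraction of $Y$ onto the subcomplex $\Pi^{-1}(\overline D)$.

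Replace $W$ by the convex subcomplex $W\cap\Pi^{-1}(\overline D)$, which still contains $\varphi(X)$. Each of its points is within distance $C_2$ of a point $F(x,s)$ with $(x,s)\in E$ and $s$ bounded above. The point $(x,s\wedge1)$ also lies in $E$, at bounded distance from $(x,s)$, and Lemma \ref{l-cone}(1) applies as before. \qed

\subsection{Proof of Theorem \ref{t-char}}
Theorem \ref{t-main} shows that (1) implies (2), and clearly (2) implies (3). Hyperbolicity of geodesic spaces and asymptotic dimension are quasi-isometry invariants. It remains to prove that a $\CAT(-1)$ hyperbolic complex $W$ of dimension at most $N$ has $\asdim W\leq N$.

Fix $o\in W$ and write $|y|=d(o,y)$. By Theorem \ref{t-BD}(2), it suffices to show that, for each $R$, the shells
$$
S_r=\{y\in W:r\leq|y|\leq r+R\}
$$
have asymptotic dimension at most $N-1$ uniformly.

Since there are finitely many shapes, there is $\eta>0$ such that each $N$-simplex contains a point at distance at least $5\eta$ from its boundary. Let $s\geq6\eta$. In each $N$-simplex, either this point or the point obtained by moving it a distance $4\eta$ towards $o$ is a point $z$ with $\bigl||z|-s\bigr|\geq2\eta$. In both cases $z$ is at distance at least $\eta$ from the boundary of the simplex. Radial projection from these points defines a map $\psi$ from
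$$
V=\big\{y:\bigl||y|-s\bigr|<\eta\big\}
$$
to the $(N-1)$-skeleton, which fixes the points already in that skeleton. It increases the lengths of geodesic segments in $V$ by at most a factor independent of $s$. The barycentric coordinates $\beta_v$, where $v$ runs over the vertices, are uniformly Lipschitz on $W$.

Let $\lambda>0$, and let $T$ be large. For $r\geq T+6\eta$, take $s=r-T$. For $y\in S_r$, let $\pi(y)$ be the point of $[o,y]$ with $|\pi(y)|=s$. If $y,y'\in S_r$ and $d(y,y')\leq\lambda$, comparison with the hyperbolic plane gives
$$
\sinh\frac{d(\pi(y),\pi(y'))}2\leq\frac{\sinh s}{\sinh r}\sinh\frac\lambda2\leq e^{-T}\sinh\frac\lambda2.
$$
Hence we can fix $T$, independently of $r$, so that for all such $y,y'$ the segment $[\pi(y),\pi(y')]$ lies in $V$ and
\begin{equation}\label{e-bary}
|\beta_v(\psi\pi(y))-\beta_v(\psi\pi(y'))|<1/N\quad\text{for all }v.
\end{equation}

A point of the $(N-1)$-skeleton has at most $N$ nonzero barycentric coordinates. Therefore the sets
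$$
U_v=\{y\in S_r:\beta_v(\psi\pi(y))\geq1/N\}
$$
cover $S_r$. By \eqref{e-bary}, a subset of $S_r$ of diameter at most $\lambda$ containing $y$ meets $U_v$ only if $\beta_v(\psi\pi(y))>0$. So it meets at most $N$ members. Each $U_v$ lies within distance $T+R+C$ of $v$, where $C$ depends only on the shapes. Finally, the shells with $r<T+6\eta$ have uniformly bounded diameter. This gives the required uniform bound. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{c-group}]
By \cite{BL}, $\asdim G=N$. A Cayley graph has bounded growth, so Theorem \ref{t-main} gives a complex of bounded valence and dimension at most $N$. This complex is proper. Its dimension will therefore equal $N$ once the second assertion is proved.

Let $W'$ be a proper $\CAT(0)$ space quasi-isometric to $G$. Its boundary is homeomorphic to $\partial_\infty G$. Let $\gamma_\zeta$ be the geodesic ray from a fixed base point to $\zeta\in\partial_\infty W'$. The maps
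$$
\partial_\infty W'\times[0,1]\to W',\qquad(\zeta,s)\mapsto\gamma_\zeta(T+s),
$$
are continuous, and the diameters of their fibers tend uniformly to zero as $T\to\infty$. Since the source is compact, pulling back fine covers shows that its dimension is at most $\dim W'$. By Theorem \ref{t-top}(2), $N\leq\dim W'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-univ}]
The index set $J$ and the profiles $g_j$ chosen in this section depend only on $N$. Let $\mathbb U^N$ be the corresponding complex with $Q_j=\{0,1,2,\dots\}$ and $*_j=0$ for all $j$. It is $\CAT(-1)$ by Lemma \ref{l-CAT}.

If $X$ is separable and $\asdim X\leq N$, then $Z$ is countable, and so are the color sets used for $X$. Thus $Y$ embeds isometrically as a subcomplex of $\mathbb U^N$, and the image of $W$ is convex. The converse follows from Theorem \ref{t-char}.
\end{proof}

\end{document}
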